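\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Threshold theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\bH}{\mathbf H}
\newcommand{\Hc}{H_{\rm c}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\hn}[1]{[\![#1]\!]}
\newcommand{\sD}{\mathsf D}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\rr}{{\triangleright}}
\newcommand{\lf}{{\triangleleft}}

\title{Effective Hamiltonians and an Accuracy Threshold for Analogue Quantum Simulation}
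\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an accuracy threshold theorem for analogue quantum simulation with static control errors. Given a real $n$-qubit Hamiltonian with polynomially many Pauli terms, we construct a finite-range Hamiltonian with bounded couplings on polynomially many spins in three dimensions. Its lowest $2^n$ levels reproduce the given spectrum to inverse-polynomial accuracy, up to a shift and an inverse-polynomial scale factor. This remains true after the addition of an arbitrary finite-range perturbation whose strength per site is below a constant, and the simulated state can be sampled by single-spin measurements and classical decoding. The construction applies to linear interpolations, so that the gap and the output of an adiabatic algorithm are protected as well. The logical interactions are tunnelling amplitudes across logarithmically small patches of a non-abelian code. We control them by a convergent sequence of local unitary conjugations, and bound them from below by means of an exact factorization of the perturbation series.
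\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Scope of the paper}

An analogue quantum simulator is a spin system built so that its low-lying states reproduce those of a prescribed Hamiltonian. Its couplings can be set only with finite precision. The resulting error is an extensive operator, far larger in norm than the level spacings to be resolved. In this paper we show that a \emph{fixed} precision per coupling is nevertheless enough, whatever the size of the system.

For quantum circuits, the corresponding statement is the threshold theorem \cite{AB}. The lack of a counterpart for computation with Hamiltonians has been pointed out repeatedly \cite{YSB,BFZ,LT}. The available results are of four kinds.
\begin{itemize}
\item Universal simulators \cite{CMP,KPBC,ZA} reproduce whole spectra, but need couplings whose relative precision improves with the system size. The error rate that the recent adiabatic construction of \cite{DCST} is shown to tolerate is likewise inverse polynomial. At a fixed error rate, there are guarantees for intensive observables of stable models \cite{TFC}.
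\item Energy penalties \cite{JFS,BFZ,Cao,GZ} suppress errors to a degree set by the strength of the penalty. Raising the distance of the code instead leads to logical terms of high weight \cite{YSB}. For classical cost functions, repetition codes reduce random control errors \cite{YBL}.
\item Topological codes tolerate perturbations of fixed strength \cite{BHM,DKL,YL}, because all logical states have nearly the same energy. One can compute with them by deforming the code gate after gate \cite{Ces}, but this does not produce a logical Hamiltonian.
\item Fault-tolerant circuits can be written into ground states \cite{Miz,ABN}, and tolerance of implementation errors is asserted in \cite{Miz}. To our knowledge, the spectra of these Hamiltonians have not been controlled under general extensive perturbations of fixed strength.
\end{itemize}

Our argument has three parts.
\begin{itemize}
\item[(I)] Logical spins are stored in patches of a quantum double code \cite{Kit} of height $L$, with $L$ logarithmic in the size of the problem. Weak couplings of strength $g$ along the sides of the patches generate prescribed logical operators, of order $g^L$. A convergent expansion shows that all other logical operators are of order $g^{2L}$ (Sections \ref{s:pert} and \ref{s:eff}).
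\item[(II)] The errors change the coefficients of the prescribed operators by factors exponential in $L$. We prove that they cannot cancel these coefficients or reverse their signs (Section \ref{s:eff}). This is the main new estimate.
\item[(III)] We design a logical Hamiltonian for which the values of the coefficients do not matter. All its terms but two are frustration-free constraints, and each of the remaining two carries a whole target Hamiltonian (Section \ref{s:sim}).
\end{itemize}
Section \ref{s:read} treats the readout.

\subsection{Models and results}

\paragraph{Targets.} A \emph{target} is an operator $H=\sum_a p_a\sigma_a$ on $n$ qubits, where the $\sigma_a$ are real symmetric Pauli strings and the $p_a$ are real, with $\sum_a|p_a|\le1$. No locality is required. Every real local Hamiltonian is a multiple of a target. A complex $H$ is reduced to the real operator $H\oplus\overline H$ by one extra qubit \cite{CMP}, which doubles each level. For two targets we write $H_\sigma=(1-\sigma)H_0+\sigma H_1$. The word ``polynomial'' refers to $n$, the length of the description of the targets, and the inverse accuracy $1/\epsilon$.

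\paragraph{Errors.} Consider spins placed at points of $\mathbb Z^3$, with the maximum distance. An \emph{$(r,\delta)$-error} is an operator $V=\sum_eV_e$, with one term for each spin $e$, where $V_e$ is self-adjoint, acts within distance $r$ of $e$, and has $\|V_e\|\le\delta$. The error is unknown to us and may be chosen adversarially.

\begin{theorem}
There is a fixed finite spin dimension such that, for every $r\ge1$, there is a $\delta>0$ with the following property. Given targets $H_0,H_1$ and $\epsilon\in(0,1/4)$, one can construct in polynomial time Hamiltonians $\bH_0,\bH_1$ on polynomially many spins in $\mathbb Z^3$, and a classical polynomial-time decoder. Each term of $\bH_0$ and $\bH_1$ has norm at most $1$ and acts on at most four spins, at mutual distances at most $2$. Each spin belongs to a bounded number of terms.

For every $s\in[0,1]$ and every $(r,\delta)$-error $V$, put
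\[
\bH=(1-s)\bH_0+s\bH_1+V .
\]
Then there are numbers $E\in\mathbb R$, $\lambda\ge1/\poly$ and $\sigma\in[0,1]$, with $\sigma=s$ if $s\in\{0,1\}$, and an isometry $\cE$ from $(\mathbb C^2)^{\otimes n}$ onto the span of the $2^n$ lowest eigenvectors of $\bH$, such that:
\begin{itemize}
\item[\rm(R1)] $\|\cE^*\bH\cE-E-\lambda H_\sigma\|\le\epsilon\lambda$.
\item[\rm(R2)] The rest of the spectrum of $\bH$ lies above $E+\lambda/\epsilon$.
\item[\rm(R3)] For every unit vector $\psi$, measure each spin of $\cE\psi$ in its standard basis and apply the decoder. The output $x\in\{0,1\}^n$ has a law within $\epsilon$ of $|\psi(x)|^2$ in total variation.
\end{itemize}
The polynomials depend only on $r$.
\end{theorem}

To simulate a single Hamiltonian, take $s=1$. The scale $\lambda$ must be allowed to depend on $V$, since a small multiple of $\bH_1$ is an admissible error.

\begin{corollary}
Suppose that $H_\sigma$ has a unique ground state and a gap at least $\Delta\ge4\epsilon$ for all $\sigma\in[0,1]$. Let $V(s)$ be a $C^2$ family of $(r,\delta)$-errors with polynomially bounded first and second derivatives. Then $(1-s)\bH_0+s\bH_1+V(s)$ has a unique ground state and a gap at least $1/\poly$ for all $s$. Starting from its ground state at $s=0$, an evolution of polynomial duration followed by decoding samples the ground state of $H_1$ with error $O(\epsilon/\Delta)$.
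\end{corollary}

Such interpolations are universal for quantum computation \cite{ADK,BL}. In particular, the output of any quantum circuit can be read from the ground state of \emph{every} Hamiltonian in a ball of fixed radius around a suitable $\bH_1$.

\paragraph{Limitations.} The theorem concerns errors in the Hamiltonian of a closed system. We do not treat a heat bath, faulty final measurements, or the preparation of the initial ground state in the corollary. The isometry $\cE$ is not a local encoding in the sense of \cite{CMP}. The spin dimension is very large and $\delta$ is very small.

\section{The Perturbation Technique}\label{s:pert}

\subsection{Foreword}

We block-diagonalize the Hamiltonian by unitary conjugations whose generators are sums of local operators, built with local ground-state projections. This technique is due to \cite{DFFR,DFF}. Convergent iterations of it for topological codes appear in \cite{BHM,DKL,YL}. From \cite{DKL,YL} we take the bookkeeping of violated checks, which lets energy denominators compensate for their number. We give a full proof, because our code is not a stabilizer code and because we need to follow each monomial of the expansion.

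The letter $C$ denotes constants that depend only on $r$ and on a finite group $G$. The group will be fixed once and for all in Section \ref{ss:group}.

\subsection{Notation, definitions and preliminary results}

\subsubsection{The code}

\paragraph{Patches.} Let $L\ge5$ be a power of $5$, let $W=wL-1$ with an integer $w$ chosen below, and let $J\subset\{1,\dots,L\}$ be an interval. A \emph{patch} has vertices $(u,v)$, with $0\le u\le W$ and $v\in J$. We call $v$ the row. The columns $u=0$ and $u=W$ are the \emph{sides}, and the other vertices are \emph{interior}. Neighbouring vertices are joined by edges oriented rightwards or upwards, except that there are no edges along the sides.

Each edge $e$ carries a spin $\mathbb C[G]$, with standard basis $\ket{\omega_e}$, $\omega_e\in G$. We stack $N$ patches. The spin of the edge with midpoint $(u,v)$ in patch $i$ sits at $(i,2u,2v)$. The simulator has $J=\{1,\dots,L\}$, and shorter intervals serve as auxiliary systems.

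\paragraph{Checks.} A $G$-valued function $\varphi$ on the vertices acts by
$\omega_{yy'}\mapsto\varphi_y\omega_{yy'}\varphi_{y'}^{-1}$. We write $A^\varphi$ for this unitary and $d\varphi$ for the image of the trivial configuration. We write $A^h_y$ when $\varphi$ equals $h$ at $y$ and $1$ elsewhere.

For an interior vertex $x$ put $Q_x=1-|G|^{-1}\sum_hA_x^h$. For a face $x$, let $Q_x$ project onto the configurations with nontrivial product around $x$; the faces at the sides have three edges. These commuting projections are the \emph{checks} \cite{Kit,BSW}. We set
\[
\Hc=\sum_xQ_x,\qquad P_X=\prod_{x\in X}(1-Q_x),
\]
and denote by $P$ the projection onto $\ker\Hc$, the \emph{code space}. It has an orthonormal basis $\ket\gamma$, $\gamma\in G^N$. In patch $i$, this vector is the uniform superposition of the configurations $d\varphi$ with $\varphi=\gamma_i$ on the left side and $\varphi=1$ on the right side.

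An operator is \emph{diagonal} on a set of edges if it commutes with all functions of their variables $\omega_e$. The next lemma is a form of the local indistinguishability of quantum double states (compare \cite{Cui}).

\begin{lemma}\label{l:tqo}
Let $W\ge10$ and $v\in J$. Let $O$ be diagonal on the horizontal edges of row $v$, and suppose that in every patch it acts only on the edges of a rectangle $B'$ of width at most $W/2$. Enlarge $B'$ by one step in each possible direction, to a rectangle $B$. Let $X$ consist of the checks at the vertices and faces of $B$, in the patches on which $O$ acts.
\begin{itemize}
\item[\rm(a)] $P_XOP_X=\av OP_X$ for a number $\av O$.
\item[\rm(b)] If $O$ acts only on edges with both ends in rows $\le v$, then $\av O$ is unchanged when the rows above $v$ are deleted. The same holds upside down.
\end{itemize}
\end{lemma}

\begin{proof}
By linearity we may consider a single patch. Let $\Gamma$ consist of the edges of $B$ in row $v$, and of those segments of the perimeter of $B$ that do not lie on the perimeter of the patch. Since $B$ does not reach both sides, $\Gamma$ is connected. It contains all vertices at which $B$ meets an outside edge, and it reaches a side if $B$ does. Moreover, $O$ is diagonal on $\Gamma$.

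The configurations on $B$ that satisfy the face checks are the $d\varphi$. We make $\varphi$ unique by requiring $\varphi=1$ on the side if $B$ reaches one, and at a fixed vertex of $\Gamma$ otherwise. By the vertex checks, a vector in the range of $P_X$ has the form
\[
\psi=\sum_\varphi\ket{d\varphi}\otimes A_{\rm out}^\varphi\chi ,
\]
where $A^\varphi_{\rm out}$ acts outside $B$ and depends only on $\varphi|_\Gamma$. If $\bra{d\varphi'}O\ket{d\varphi}\ne0$, then $d\varphi=d\varphi'$ on $\Gamma$, and hence $\varphi=\varphi'$ there. So $\bra{\psi'}O\ket\psi$ is a fixed multiple of $\av{\chi'|\chi}$, and therefore of $\av{\psi'|\psi}$. This proves (a).

For (b), write $\av O=\bra\gamma O\ket\gamma$ as a normalized double sum over $\varphi,\varphi'$. A nonzero term has $\varphi=\varphi'$ in row $v$, and then in all higher rows. The sum over the higher rows cancels against the normalization.
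\end{proof}

\subsubsection{Interactions and monomials}

\paragraph{String terms.} A \emph{type} $j$ consists of a side, a sign $\theta_j$, and an involution $h_j\in G^N$ that is nontrivial in one patch or in two adjacent patches. Different types with the same side must have different involutions. For each row $v$, let $y(i,v)$ be the vertex of patch $i$ on that side, and put
\[
O_{j,v}=\theta_j\prod_iA^{h_{j,i}}_{y(i,v)},\qquad \bar O_j=\prod_{v\in J}O_{j,v}.
\]
The involution $O_{j,v}$ acts on at most two edges. A product of the $O_{j,v}$ over an interval of rows commutes with all checks except the faces at the two ends of the interval. Thus $\bar O_j$ commutes with all checks. On the code space it is $\theta_j^{|J|}$ times the map $\gamma\mapsto h_j\gamma$ (left side) or $\gamma\mapsto\gamma h_j$ (right side).

\paragraph{The full interaction.} We study
\begin{equation}\label{e:H}
\bH=\Hc-\sum_jg_j\sum_vO_{j,v}+\sum_eV_e=\Hc+\sum_\alpha z_\alpha V_\alpha .
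\end{equation}
A \emph{term} $\alpha$ is either a string term $(j,v)$, with $V_\alpha=-O_{j,v}$ and $z_\alpha=g_j$, or an error term, with $V_\alpha=V_e/\delta$ and $z_\alpha=\delta$. For now the $z_\alpha$ are independent real variables.

Let $X_\alpha$ be the set of checks that act on an edge in the support of $\alpha$. The term \emph{occupies} all rows from the lowest to the highest endpoint of these edges. In particular, $(j,v)$ occupies only row $v$. The system on $J$ contains the terms that occupy only rows in $J$. Let the integer $\rho=\rho(r)$ bound the size and diameter of $X_\alpha$ and the number of occupied rows. We choose $w=w(r)$ so that $W\ge4\rho L+10$.

If $\alpha$ lies above row $v$, then so do the centres of all checks in $X_\alpha$. These checks and $V_\alpha$ act only on edges with both ends in rows $\ge v$, and are diagonal on row $v$. The same holds upside down.

\paragraph{Monomials.} A \emph{monomial} $m$ is a finite multiset of terms, with degree $|m|$ and value $z^m=\prod_{\alpha\in m}z_\alpha$. Put $X_m=\bigcup_{\alpha\in m}X_\alpha$, and let $\cA_m$ be the unital algebra generated by the $V_\alpha$, $\alpha\in m$, and the $Q_x$, $x\in X_m$. It commutes with the checks outside $X_m$, and with $\cA_{m'}$ if $X_m\cap X_{m'}=\emptyset$.

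A nonempty monomial is \emph{connected} if the intersection graph of its sets $X_\alpha$ is connected. A connected monomial is \emph{short} if $|m|<2L$ and some row of $J$ is unoccupied. Otherwise it is \emph{long}. Connected multiples of long monomials are long.

Lemma \ref{l:tqo} applies to $\cA_m$ when $m$ is short. The required checks lie in
\[
\widehat X_m=\{x:\dist(x,X_m)\le\rho'|m|\}
\]
for a suitable constant $\rho'$. Applying the lemma to $O$ and to $O^*O$, we get
\begin{equation}\label{e:tqo}
POP=\av OP,\qquad OP=0\ \Longrightarrow\ OP_{\widehat X_m}=0
\qquad(O\in\cA_m,\ m\text{ short}).
\end{equation}

\subsubsection{Norms}

For a set $\xi$ of checks, let $O^\xi$ be the component of $O$ that anticommutes with $1-2Q_x$ for $x\in\xi$ and commutes with it for $x\notin\xi$. The norm $|O|=\sum_\xi\|O^\xi\|$ is submultiplicative, invariant under adjoints, and at least $\|O\|$. If $O\in\cA_m$, then $O^\xi\in\cA_m$, and only sets $\xi\subset X_m$ occur. We have $|V_\alpha|\le2^\rho$. On the range of $O^\xi P$, exactly the checks in $\xi$ are violated.

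A \emph{series} is a sum $F=\sum_mz^mF_m$ over connected monomials, with $F_m\in\cA_m$. Commutators of series are series. Define
\[
\|F\|_t=\max_x\sum_{m:\,x\in X_m}t^{|m|}|F_m|,\qquad
\hn F_t=\max_x\sum_{m:\,x\in\widehat X_m}t^{|m|}|F_m| .
\]
For $0<\eta\le1$ and $t'=te^{-\eta}$ we have
\begin{gather}
\|[S,\Hc]\|_{t'}\le C\eta^{-1}\|S\|_t,\qquad
\frac1{l!}\|\ad_S^lF\|_{t'}\le\bigl(C\eta^{-1}\|S\|_t\bigr)^l\|F\|_t,\label{e:comm}\\
\hn F_{t'}\le C\eta^{-3}\|F\|_t .\label{e:hull}
\end{gather}
Indeed, a commutator involves only overlapping sets. Summing over the point of overlap costs a factor $|X_m|\le\rho|m|$, and $|m|e^{-\eta|m|}\le1/\eta$. This gives the first bound in \eqref{e:comm}, and the second for $l=1$. For general $l$, use it $l$ times with $\eta/l$, together with $l^l\le e^ll!$. For \eqref{e:hull}, if $x\in\widehat X_m$ then some $y\in X_m$ has $e^{-\eta|m|}\le e^{-\eta\dist(x,y)/\rho'}$, and we sum over $y$.

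\subsection{The linearized step}

We call a series $D$ \emph{passive} if it contains only short monomials, and each $D_m$ is self-adjoint with $D_mP=0$.

\begin{lemma}\label{l:hom}
Let $D$ be passive, with $\hn D_t\le1/2$. Let $F$ be a self-adjoint series of short monomials. There is an anti-self-adjoint series $S$ of short monomials, with $\|S\|_{te^{-\eta}}\le C\eta^{-3}\|F\|_t$, such that $B=F+[S,\Hc+D]$ satisfies
\[
B_mP=\av{B_m}P\qquad\text{for all short }m .
\]
\end{lemma}

\begin{proof}
For short $m$ and $\xi\ne\emptyset$, define by recursion on the degree
\begin{equation}\label{e:T}
T_m^\xi=\frac1{|\xi|}\,Y_m^\xi P_{X_m},\qquad
Y_m=F_m-\sum{}'\,D_{m'}T_{m''}^{\xi''}.
\end{equation}
The primed sum runs over $m'm''=m$ and $\xi''$, subject to $X_{m'}\cap X_{m''}\ne\emptyset$ and $\xi''\cap\widehat X_{m'}\ne\emptyset$. Put $T_m=\sum_{\xi\ne\emptyset}T^\xi_m$ and $S=T-T^*$.

We have $PT_m=0$. If $\xi''\cap\widehat X_{m'}=\emptyset$, then $D_{m'}T_{m''}^{\xi''}P=0$ by \eqref{e:tqo}. Hence
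\[
B_mP=Y_mP-\Hc T_mP=Y_m^\emptyset P=PY_mP ,
\]
which is a multiple of $P$.

The map $F\mapsto T$ is linear. Suppose first that $F$ has a single monomial $m_0$, and let
$\tau=\sum_{m,\xi}t^{|m|}|\xi|\,\|T_m^\xi\|$, a finite sum. For fixed $\xi''$, the admissible $m'$ satisfy $\sum t^{|m'|}|D_{m'}|\le|\xi''|\hn D_t$. So \eqref{e:T} gives
\[
\tau\le t^{|m_0|}|F_{m_0}|+\tau/2 .
\]
Every $m$ that occurs is a connected multiple of $m_0$. Thus $\dist(x,y)\le\rho|m|$ for $x\in X_m$ and $y\in X_{m_0}$. Summing over $m_0$, we obtain
\[
\|T\|_{te^{-\eta}}\le2\|F\|_t\max_x\sum_ye^{-\eta\dist(x,y)/\rho}\le C\eta^{-3}\|F\|_t .\qedhere
\]
\end{proof}

\subsection{The transformed interaction}

\begin{prop}\label{p:nf}
There is a $t\in(0,1)$, depending only on $G$ and $r$, with the following property. For every $J$ there is a finite product $U=\cdots e^{S^{(1)}}e^{S^{(0)}}$, where the $S^{(k)}$ are anti-self-adjoint series of short monomials, such that for all $|z_\alpha|\le t$
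\begin{equation}\label{e:nf}
U\bH U^*=\Hc+D+E_*+R .
\end{equation}
Here $D$ is passive, $E_*$ is a real scalar series of short monomials, and $R$ is a self-adjoint series of long monomials. Moreover,
\[
\hn D_t\le\tfrac12,\qquad\|R\|_t\le1,\qquad\sum_k\|S^{(k)}\|_t\le1,\qquad \Hc+D\ge\tfrac12\Hc .
\]
\end{prop}

\begin{proof}
Suppose that after $k$ steps the Hamiltonian is $\Hc+D+E_*+F+R$, where $F$ is a series of short monomials. At the start $D=E_*=0$ and $F+R=\sum_\alpha z_\alpha V_\alpha$. Take $S^{(k)}=S$ and $B$ from Lemma \ref{l:hom}. Conjugation by $e^S$ gives
\[
\Hc+D+E_*+B+B'+e^{\ad_S}R,\qquad
B'=\sum_{l\ge1}\ad_S^l\Bigl(\frac F{l!}+\frac{[S,\Hc+D]}{(l+1)!}\Bigr).
\]
For short $m$, we add $\av{B_m}$ to $E_*$ and $B_m-\av{B_m}$ to $D$. The new $F$ is the short part of $B'$. The new $R$ is $e^{\ad_S}R$ plus the long part of $B+B'$.

Put $\eta_k=2^{-k}/6$ and $t_{k+1}=t_ke^{-3\eta_k}$, so that $t_k\downarrow t:=t_0/e$. Let $f_k$ be the $t_k$-norm of $F$ after $k$ steps. Suppose that $\hn D_{t_k}\le1/2$ and that $\eta_k^{-4}f_k$ is small. Use Lemma \ref{l:hom}, then \eqref{e:comm}, then \eqref{e:comm} or \eqref{e:hull}, each with loss $\eta_k$. At radius $t_{k+1}$ we find:
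\begin{itemize}
\item $\|S\|\le C\eta_k^{-3}f_k$ and $f_{k+1}\le C\eta_k^{-8}f_k^2$;
\item $\hn D$ grows by at most $C\eta_k^{-7}f_k$;
\item $1+\|R\|$ grows at most by the factor $1+C\eta_k^{-4}f_k$.
\end{itemize}
The initial norms of $F$ and $R$ are at most $Ct_0$. For small $t_0$, induction gives $f_k\le2^{-9k}f_0$, and hence the stated norm bounds. The lowest degree in $F$ at least doubles at each step, so $F=0$ once $2^k\ge2L$.

Finally, \eqref{e:tqo} and self-adjointness give
\[
\pm D_m\le|D_m|(1-P_{\widehat X_m})\le|D_m|\sum_{x\in\widehat X_m}Q_x .
\]
Therefore $\pm D\le\Hc/2$.
\end{proof}

By construction, $S_m^{(k)}$ depends only on the terms in $m$, on their sets $X_\alpha$, and on the functional $\av{\cdot}$ on $\cA_m$.

\section{Effective Hamiltonian on the code space}\label{s:eff}

\subsection{Preliminary remarks}

We now specify the couplings:
\begin{equation}\label{e:coupl}
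0\le g_j\le g\le t,\qquad\delta=g^{2\rho}.
\end{equation}
Let $\cN$ be the number of checks. The goal of this section is the following statement.

\begin{prop}\label{p:eff}
Let $J=\{1,\dots,L\}$, and let $g$ be smaller than a constant depending only on $G$ and $r$. Then $\|R\|\le\cN(Cg)^L$, and there are real numbers $c_j$ such that
\begin{gather}
\Bigl\|PRP+\sum_jc_j\bar O_jP\Bigr\|\le\cN(Cg)^{2L},\label{e:eff}\\
|c_j|\le\bigl(C(g_j+g^2)\bigr)^L,\qquad
c_j\ge(g_j/8)^L\quad\text{if }g_j\ge g^{3/2}.\label{e:cj}
\end{gather}
\end{prop}

It is known that string operators appear at the lowest nontrivial order of perturbation theory \cite{NPYK}. At fixed $g$, however, this order does not dominate: higher orders multiply it by a factor exponential in $L$. The lower bound in \eqref{e:cj} therefore requires a resummation.

\paragraph{Weights and cuts.} The \emph{weight} $\wt(m)$ counts $1$ for each string factor of $m$ and $2\rho$ for each error factor. By \eqref{e:coupl},
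\begin{equation}\label{e:wt}
|z^m|\le t^{|m|}(g/t)^{\wt(m)} .
\end{equation}
A connected monomial is \emph{spanning} if $|m|<2L$ and it occupies every row of $J$. Row $v$ is a \emph{cut of type $j$} if $(j,v)$ occurs exactly once in $m$ and no other factor occupies $v$. An occupied row that is not a cut contains an error factor or two string factors. Hence factors that occupy $\ell$ such rows have total weight at least $2\ell$.

\subsection{Factorization at a cut}

\begin{lemma}\label{l:cut}
Let $m$ be spanning for $J=[a,b]$, with a cut of type $j$ at $v$. Write $m=m_-\beta m_+$, where $\beta=(j,v)$, and $m_-$ and $m_+$ lie below and above $v$. Then
\[
PR_mP=-\kappa^{[a,b]}(m)\,\bar O_jP
\]
for a real number $\kappa^{[a,b]}(m)$, and
\begin{equation}\label{e:fact}
\kappa^{[a,b]}(m)=\kappa^{[a,v]}(m_-\beta)\,\kappa^{[v,b]}(\beta m_+).
\end{equation}
Furthermore, $\kappa^{[v,v]}(\beta)=1$ and $\kappa^{[v,v+1]}\bigl((j,v)(j,v+1)\bigr)\in\{1,2\}$.
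\end{lemma}

\begin{proof}
Set all variables not occurring in $m$ equal to zero. At $z_\beta=0$ no term occupies row $v$, so $R$ contains only monomials of degree at least $2L$.

Differentiate \eqref{e:nf} with respect to $z_\beta$ at $z_\beta=0$, and compress by $P$. The left side gives $PUV_\beta U^*P$ plus the compression of a commutator with $U\bH U^*$. Since $\Hc+D$ annihilates $P$, that commutator contributes only through $R$, hence in degrees at least $2L$. On the right side, $PDP=0$, and $E_*$ has no coefficient at $m$. Consequently,
\begin{equation}\label{e:HF}
PR_mP=-\bigl[z^{m_-m_+}\bigr]\,PUO_{j,v}U^*P\big|_{z_\beta=0},
\end{equation}
where the bracket extracts a coefficient.

The sets $X_{m_-}$ and $X_{m_+}$ are disjoint. At $z_\beta=0$, each $S^{(k)}$ thus splits into commuting parts, and $U=U_-U_+$ with $U_\pm\in\cA_{m_\pm}$. Put
\[
O_-=\prod_{v'<v}O_{j,v'},\qquad O_+=\prod_{v'>v}O_{j,v'},\qquad
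Y_\pm=U_\pm O_\pm\,(\bar O_jU_\pm^*\bar O_j).
\]
Conjugation by $\bar O_j$ fixes the checks and preserves the support of each term. So the three factors of $Y_-$ commute with the three factors of $Y_+$. Since $O_{j,v}=O_-O_+\bar O_j$, we obtain
\[
UO_{j,v}U^*=Y_-Y_+\bar O_j .
\]
The operator $Y_-$ commutes with all checks centred at height $\ge v$, and $Y_+$ with all checks centred at height $\le v$. Therefore $PY_-Y_+P=PY_-PY_+P$.

Both $Y_\pm$ are diagonal on row $v$. As $m$ is connected, they act within $2\rho L+3\le W/2$ columns of the side of $j$. By Lemma \ref{l:tqo}(a),
\[
\kappa^{[a,b]}(m)=\bigl[z^{m_-}\bigr]\av{Y_-}\cdot\bigl[z^{m_+}\bigr]\av{Y_+}.
\]
This number is real because $R_m$ and $\bar O_j$ are self-adjoint.

Now delete the rows above $v$. By Lemma \ref{l:tqo}(b) and the remark after Proposition \ref{p:nf}, this changes neither $U_-$ nor $\av{Y_-}$, and it replaces $Y_+$ by $1$. The first factor is thus $\kappa^{[a,v]}(m_-\beta)$. The second is treated in the same way. This proves \eqref{e:fact}, and also $\kappa^{[v,v]}(\beta)=1$.

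For $J=[v,v+1]$, the range of $O_{j,v}P$ violates exactly $k$ faces, where $k\in\{1,2\}$ is the number of patches on which $h_j$ is nontrivial. So $T_\beta P=-O_{j,v}P/k$ in the first step of the iteration. Formula \eqref{e:HF}, with the cut at $v+1$, gives
\[
-P[T_\beta-T_\beta^*,O_{j,v+1}]P=-(2/k)\,\bar O_jP .\qedhere
\]
\end{proof}

\subsection{Resummation}

We prove Proposition \ref{p:eff}.

\paragraph{The form of the effective Hamiltonian.} Long monomials have weight at least $L$, and $\sum_mt^{|m|}|R_m|\le\cN$. By \eqref{e:wt}, $\|R\|\le\cN(g/t)^L$, and the monomials of weight at least $2L$ contribute at most $\cN(g/t)^{2L}$.

A long monomial of weight less than $2L$ is spanning and has a cut. It cannot reach both sides. The operators $\bar O_jP$ belonging to one side are linearly independent. So, by Lemma \ref{l:cut}, $PR_mP=0$ if $m$ has cuts of two different types. This gives \eqref{e:eff} with
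\[
c_j=\sum\kappa^{[1,L]}(m)\,z^m ,
\]
summed over the spanning $m$ of weight less than $2L$ whose cuts all have type $j$.

\paragraph{Irreducible pieces.} Fix $j$, and let $0\le v<v'\le L+1$ with $(v,v')\ne(0,L+1)$. A \emph{piece} from $v$ to $v'$ is a spanning monomial for $[v,v']\cap[1,L]$, of weight less than $2L$, whose cuts have type $j$ and are exactly the rows in $\{v,v'\}\cap[1,L]$. Let $m^\circ$ be the piece $m$ with its cut factors removed, and put
\[
p(v,v')=\sum_{\text{pieces}}\kappa(m)\,z^{m^\circ},\qquad p(0,L+1)=0 .
\]
All these pieces contain a common check. Proposition \ref{p:nf}, applied to the interval $[v,v']\cap[1,L]$, gives
\begin{equation}\label{e:piece}
\sum_{\text{pieces}}|\kappa(m)|\,t^{|m^\circ|}\le t^{-2}.
\end{equation}
With $\ell=v'-v-1$ we have $\wt(m^\circ)\ge2\ell$. Hence, using also Lemma \ref{l:cut},
\begin{equation}\label{e:p}
\sum_{\text{pieces}}|\kappa(m)z^{m^\circ}|\le t^{-2}(g/t)^{2\ell},\qquad p(v,v+1)\ge1 .
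\end{equation}

Splitting a monomial at all its cuts produces a sequence of pieces, and every such sequence concatenates to a connected monomial with those cuts. By \eqref{e:fact}, $c_j$ is the part of total weight less than $2L$ of
\begin{equation}\label{e:ren}
\tilde c_j=\sum_{k\ge1}\ \sum_{0=v_0<v_1<\dots<v_{k+1}=L+1}g_j^k\prod_{l=0}^kp(v_l,v_{l+1}).
\end{equation}
Summing \eqref{e:p} over the sets of cuts gives $|c_j|\le t^{-2L-2}(g_j+g^2/t^2)^L$, which is the upper bound in \eqref{e:cj}. From \eqref{e:wt} and \eqref{e:piece} we get
\begin{equation}\label{e:tail}
|\tilde c_j-c_j|\le(g/t)^{2L}\,2^Lt^{-L-2}\le(Cg)^{2L}.
\end{equation}

\paragraph{The lower bound.} Let $g_j\ge g^{3/2}$. Define $Z_0=1$ and
\[
Z_v=g_j\sum_{\ell=0}^{v-1}Z_{v-1-\ell}\;p(v-1-\ell,v),
\]
so that $\tilde c_j=Z_{L+1}/g_j$. We claim that $Z_v\ge(g_j/2)Z_{v-1}>0$. If this holds up to $v-1$, then \eqref{e:p} yields
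\[
\frac{Z_v}{g_jZ_{v-1}}\ge1-t^{-2}\sum_{\ell\ge1}\Bigl(\frac{2g^2}{t^2g_j}\Bigr)^\ell\ge\frac12
\]
for small $g$, since $g^2/g_j\le g^{1/2}$. Hence $\tilde c_j\ge2^{-L-1}g_j^L\ge(g_j/4)^L$. For small $g$, the error \eqref{e:tail} is at most $(g_j/8)^L$. So $c_j\ge(g_j/8)^L$, and the proof is complete. \qed

\section{Readout of the dressed code states}\label{s:read}

\subsection{Summary}

The dressed states $U^*\ket\gamma$ contain a positive density of virtual excitations and depend on the unknown error. We show that they can still be decoded. The proof combines the fault-path estimates of \cite{TB,AGP} with a crossing argument from fractal percolation \cite{CCD}.

\begin{prop}\label{p:dec}
Let $J=\{1,\dots,L\}$ and let $g$ be small, depending only on $G$ and $r$. There is an algorithm, running in time $C^L$, that maps a configuration of one patch to an element of $G$ and has the following property.

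Let $I$ be a set of $\nu$ patches, with $\nu$ odd, and let $b_i:G\to\{0,1\}$ for $i\in I$. Let $\Psi$ be a unit vector in the span of the $\ket\gamma$ with $b_i(\gamma_i)=b$ for all $i\in I$. Measure the edges of $U^*\Psi$, decode the patches in $I$, apply the $b_i$ and take the majority. The result differs from $b$ with probability at most $4^{-\nu}$.
\end{prop}

\subsection{The decoder}

The vertices of a patch form $w$ squares of side $L$. Divide each square into $5\times5$ blocks, and continue down to single vertices. Given a set $\Phi$ of vertices, call a vertex \emph{bad} if it belongs to $\Phi$. Call a larger block bad if at least two of its $25$ children are bad. The set $\Phi$ is \emph{sparse} in the patch if none of the $w$ squares is bad. Subsets of sparse sets are sparse.

\paragraph{Crossings.} If $\Phi$ and $\Phi'$ are sparse, some path of vertices joins the two sides and avoids $\Phi\cup\Phi'$. To see this, call a block \emph{clean} if it is bad for neither set. A clean block has at most two children that are not clean. So at least three of its five rows of children are entirely clean, and likewise for columns. Two adjacent clean blocks therefore share an entirely clean row or column.

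Let the core of a clean vertex be itself. Let the core of a larger clean block be the union of the cores of the children in its entirely clean rows and columns. By induction, cores are connected, they meet all four borders of their block, and the cores of adjacent clean blocks contain neighbouring vertices. The cores of the $w$ squares contain the required path.

\paragraph{The rule.} Given a configuration $\omega$, consider functions $\varphi$ equal to a constant $\gamma$ on the left side and to $1$ on the right side. The \emph{defect set} of $\varphi$ consists of the endpoints of the edges on which $\omega\ne d\varphi$. The decoder outputs $\gamma$ if some such $\varphi$ has a sparse defect set, and outputs $1$ if there is none.

Two solutions have the same $\gamma$, since both equal the product of $\omega$ along a path avoiding their defect sets. A solution is found by dynamic programming from left to right. One stores $\varphi$ and the defect flags on two columns, and the number of bad children so far in each block met by the current column. There are at most $C^L$ such states.

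\subsection{Fault paths}

Write $U^*$ as a time-ordered exponential of the anti-self-adjoint terms $-z^mS_m^{(k)}$, and expand it into words. Assign to a term the endpoints of all edges on which the checks in $X_m$ act; there are at most $C|m|$ of them. The \emph{fault set} $\Phi$ of a word is the union of these sets. For a function $f$ of $\Phi$, let $U[f]$ be the sum of the words with coefficients $f(\Phi)$. It is linear in $f$.

Fix a set $Y$ of vertices. Resum the terms that do not meet $Y$ into unitary propagators. If $Y\subset\Phi$, the remaining terms have total degree at least $|Y|/C$. Hence
\begin{equation}\label{e:fault}
\bigl\|U[1_{Y\subset\Phi}]\bigr\|\le(g/t)^{|Y|/C}\exp\Bigl(C|Y|\sum_k\|S^{(k)}\|_t\Bigr)\le\zeta^{|Y|},
\end{equation}
where $\zeta\to0$ as $g\to0$.

Consider a Boolean function of $k$ indicators that vanishes unless at least $l$ of them equal $1$. It is a multilinear polynomial with no monomials of degree less than $l$, and the absolute values of its coefficients sum to at most $3^k$. Apply this with $k=25$ and $l=2$, and take $3^{25}\zeta\le1$. By induction on the block size, starting from \eqref{e:fault}, any $k'$ distinct blocks of equal size satisfy
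\[
\bigl\|U[\text{all are bad}]\bigr\|\le\zeta^{k'} .
\]
Applying the same observation twice more, we get
\[
\bigl\|U[\Phi\text{ is not sparse in a majority of }I]\bigr\|\le3^\nu(3^w\zeta)^{\nu/2}\le2^{-\nu}
\]
for small $g$.

A word changes only edges with both ends in its fault set. Acting on $\ket\gamma$, it thus produces configurations that are decoded to $\gamma_i$ in every patch where $\Phi$ is sparse. So only the words just estimated contribute to a wrong majority. This proves Proposition \ref{p:dec}. \qed

\section{Construction of the simulator}\label{s:sim}

\subsection{The logical chain}\label{ss:chain}

We first transfer the targets to a frustration-free chain. We use history states \cite{KSV}, as is done for simulation in \cite{KPBC,ZA}, with a sweeping clock in the manner of \cite{AGIK}.

\paragraph{The circuit.} Round the coefficients of $H_b$, $b=0,1$, and pad with cancelling pairs $\pm1$. This gives
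\[
H_b'=\frac1{2^k}\sum_{y=1}^{2^k}\sigma_{b,y},\qquad\|H_b'-H_b\|\le\epsilon/2 ,
\]
where $2^k$ is polynomial and the $\sigma_{b,y}$ are signed real symmetric Pauli strings.

Prepare a control qubit and a $k$-qubit register for $y$ with every qubit in the state $\ket+$, and prepare work qubits in $\ket0$. \emph{Test $b$} applies $\sigma_{b,y}$ to the $n$ system qubits if the control is $1$. It is a polynomial circuit of NOT, CNOT, Toffoli, $Z$ and controlled-$Z$ gates. After it, the operator $X$ on the control has the matrix elements of $H_b'$ between system inputs.

Our circuit performs test $0$, undoes it, performs test $1$, and undoes it. It then makes $\nu$ copies of each system bit by CNOT gates. Here $\nu$ is odd and $4n2^{-\nu}\le\epsilon/4$. Let $n'$ be the number of qubits, not counting the copies.

\paragraph{The clock.} Take $4N$ cells. Each holds a data qubit, a marker qubit, and one of the symbols $\sD,\sR,\sL,\rr,\lf,\sL',\rr',\lf'$. The \emph{legal} strings are
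\[
\sL'^{\,x}\rr'\sR^y,\qquad\sL'^{\,x}\lf'\sR^y,\qquad
\sD^k\sL^x\rr\sR^y,\qquad\sD^k\sL^x\lf\sR^y\qquad(k\ge1;\ x,y\ge0).
\]
Legality is a condition on adjacent pairs and on the two end cells. The moves are
\[
\rr\sR\to\sL\rr,\qquad\rr\to\lf\ \text{ in the last cell},\qquad\sL\lf\to\lf\sR ,
\]
their primed versions, and the \emph{closing} moves
\[
\lf'\sR\to\sD\rr\ \text{ in the first two cells},\qquad\sD\lf\sR\to\sD\sD\rr .
\]
Moves and their inverses preserve legality. They arrange the legal strings in a single path of $\mathcal T=4N(4N+1)$ times, which starts at $\rr'\sR^{4N-1}$. \emph{Round $k$} consists of the strings with $k$ symbols $\sD$.

\paragraph{The gates.} Initially the $n'$ circuit qubits occupy cells $2,\dots,n'+1$, whose markers are $1$. All other data and marker qubits are $0$. Round $0$ applies no gates. In round $k\ge1$:
\begin{itemize}
\item The right move across cells $x,x+1$ swaps their data qubits if the marker of $x+1$ is $1$. The sweep thus rotates the block of circuit qubits by one place.
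\item The left move swaps the data and the markers of the two cells. The sweep shifts the block to cells $k+2,\dots,k+n'+1$ and brings a fresh $0$ to cell $k+1$, provided $k+n'<4N$.
\item The closing move applies a chosen permutation matrix with signs to the data of cells $k+1,\dots,k+4$.
\end{itemize}
In $n'$ rounds we can apply a swap or a circuit gate to any consecutive qubits of the block. We can also copy a bit into the cell being closed, which is never touched again. So the circuit is executed in a polynomial number $k_*$ of rounds, independent of $N$. Later closing moves apply no gate.

We put the copies at least four cells apart. We also arrange rounds $k_0,k_1\ge1$ such that, at the start of round $k_b$, test $b$ has just been completed and the control is in cell $k_b+1$. Finally we choose $N$, polynomial and so large that $4N>k_*+n'$ and rounds $0,\dots,k_*$ make up at most a fraction $(\epsilon/8)^2$ of all times.

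\paragraph{The terms.} We use three kinds of positive semidefinite terms:
\begin{itemize}
\item Projections onto the forbidden pairs and end symbols.
\item For each position and each move $c\to c'$ with gate $u$, the operator
\[
\tfrac12\bigl(\ket c\bra c+\ket{c'}\bra{c'}-\ket{c'}\bra c\otimes u-\ket c\bra{c'}\otimes u^*\bigr).
\]
\item For each qubit with a prescribed initial state, the projection onto the orthogonal state, multiplied by $\ket{\rr'}\bra{\rr'}$ in its cell. Only the system qubits are unconstrained.
\end{itemize}
Each term involves at most five consecutive cells. Group the cells in fours, into $N$ \emph{sites} of fixed dimension $d$. The sum of the terms becomes $\sum_i\mathsf h_i$, with $\mathsf h_i\ge0$ acting on sites $i,i+1$. No $\mathsf h_i$ is diagonal, since it includes a move across its bond.

The kernel of $\sum_i\mathsf h_i$ is the range of the isometry
\[
\mathcal H\psi=\mathcal T^{-1/2}\sum_\tau\ket\tau\otimes\psi_\tau ,
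\]
where $\psi_\tau$ is the state of the qubits at time $\tau$ for the system input $\psi$. The gap is at least $1/(C\mathcal T^2)$. Indeed, the legal subspace is invariant, and the sum is at least $1$ on its complement. On the legal subspace, conjugate away the gates and diagonalize the input projections. For correct inputs one obtains half the Laplacian of the path. For wrong inputs one obtains, in addition, a potential that is at least $1$ at some time. In both cases the bound follows from the Cauchy--Schwarz inequality along the path.

Let $\mathsf f_b$ be the projection onto $\sD\rr$ in cells $k_b,k_b+1$, times $X$ on the data of cell $k_b+1$. The projection selects a single time, so
\begin{equation}\label{e:flag}
\mathcal H^*\mathsf f_b\mathcal H=\mathcal T^{-1}H_b' .
\end{equation}
All the $\mathsf h_i$ and $\mathsf f_b$ belong to one finite list $\mathcal S$ of rational symmetric matrices on $\mathbb C^d\otimes\mathbb C^d$. This list does not depend on the targets or on $\epsilon$.

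\subsection{The group and the string terms}\label{ss:group}

The string terms produce only multiplications by involutions. We obtain the matrices in $\mathcal S$ as compressions of such multiplications, by a variant of the linear-combination-of-unitaries method \cite{CW}.

\paragraph{Dilation.} Twice a matrix unit is a sum of two signed permutation matrices. So there are positive integers $M,a$ such that every $\mathsf h\in\mathcal S$ can be written as
\[
M\mathsf h=\sum_{y=1}^aS_y\otimes S'_y ,
\]
with signed permutation matrices $S_y,S_y'$, after padding with cancelling pairs. Give each site a left and a right ancilla $\mathbb C^a\otimes\mathbb C^2$. Its space is then $\mathbb C^q$, with $q=4a^2d$.

On $\mathbb C^d$ and the right ancilla of site $i$, define
\[
A_{\mathsf h}=\sum_y\ket y\bra y\otimes\bigl(\ket0\bra1\otimes S_y+\ket1\bra0\otimes S_y^{\sf T}\bigr).
\]
Define $A'_{\mathsf h}$ in the same way with the $S_y'$, on $\mathbb C^d$ and the left ancilla of site $i+1$. Both are involutions and signed permutations. If $\Omega$ is the standard maximally entangled vector of these two ancillas, then
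\begin{equation}\label{e:lcu}
\bra\Omega A_{\mathsf h}\otimes A'_{\mathsf h}\ket\Omega=\frac1{2a}\,M(\mathsf h+\mathsf h^{\sf T})=\frac Ma\,\mathsf h .
\end{equation}
We let $G$ be the group of all signed $q\times q$ permutation matrices, and assign one patch to each site. Since $L$ is odd, $\bar O_j$ carries the sign $\theta_j$.

\paragraph{Left constraints.} Let $K\subset G$ be the stabilizer of the line through the first basis vector $e_1$, and write $he_1=\chi(h)e_1$ for $h\in K$. The group $K$ is generated by involutions. In each patch, introduce a left type with sign $\chi(h)$ for each involution $h\in K$.

The conditions $\bar O_j=1$ select the functions on $G$ with $f(h\gamma)=\chi(h)f(\gamma)$. These form a space of dimension $|G|/|K|=q$, consisting of the functions
\[
f_\psi(\gamma)=\bra{e_1}\gamma\ket\psi,\qquad\psi\in\mathbb C^q .
\]
The map $\psi\mapsto f_\psi$ is a multiple of an isometry. Right multiplication by an involution $h$ sends $f_\psi$ to $f_{h\psi}$. Different basis vectors of $\mathbb C^q$ give functions with disjoint supports, so $\gamma$ determines the standard basis label of the site.

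\paragraph{Right constraints.} For each bond, and each involution $\tau$ among the signed permutations of $\mathbb C^{2a}$, introduce the right type with sign $+$ that acts as $\tau\otimes\tau$ on the two ancillas of the bond. These $\tau$ generate an irreducible group, so the only invariant vector is $\Omega$. The two unused ancillas at the ends of the chain are fixed in the same way, by types for all transpositions.

The sum of $1-\bar O_j$ over all constraints splits into commuting blocks taken from a finite list. Hence it has a gap at least $1/C$. Its kernel is the range of an isometry $\iota$ from $(\mathbb C^d)^{\otimes N}$ into the code space.

\paragraph{The remaining types.} For each $\mathsf h$ among the $\mathsf h_i$ and $\mathsf f_b$, introduce on its bond the right type with involution $(A_{\mathsf h},A_{\mathsf h}')$ and sign $-$. By \eqref{e:lcu},
\[
-\iota^*\bar O_j\iota=(M/a)\,\mathsf h .
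\]
These involutions differ from each other and from the constraints, because their compressions are distinct and not scalar. The couplings are
\begin{equation}\label{e:gs}
g_j=\begin{cases}
g&\text{for the constraints},\\
g^{1.2}&\text{for the }\mathsf h_i,\\
(1-s)g^{1.3}\ \text{ and }\ sg^{1.3}&\text{for }\mathsf f_0\text{ and }\mathsf f_1 .
\end{cases}
\end{equation}
With this choice, \eqref{e:H} has the form $(1-s)\bH_0+s\bH_1+V$. The terms of $\bH_0$ and $\bH_1$ have the properties stated in the theorem.

\subsection{The low-lying spectrum}

We use first-order degenerate perturbation theory in the following standard form \cite{BDL}.

\begin{lemma}\label{l:proj}
Let $A\ge\Delta(1-\Pi)$, where $\Pi$ projects onto $\ker A$. Let $B$ be self-adjoint with $\|B\|\le\Delta/16$. There is a unitary $Y$, with $\|Y-1\|\le C\|B\|/\Delta$, such that $Y^*(A+B)Y$ commutes with $\Pi$ and is at least $\Delta/2$ on the range of $1-\Pi$. On the range of $\Pi$ it differs from $\Pi B\Pi$ by at most $C\|B\|^2/\Delta$.
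\end{lemma}

\begin{proof}
The Riesz projection of $A+B$ for the circle of radius $\Delta/2$ around $0$ is within $C\|B\|/\Delta$ of $\Pi$. Let $Y$ be the direct rotation of $\Pi$ onto it. The lower block $A'$ has norm at most $\|B\|$. It satisfies $\Pi BY\Pi=\Pi Y\Pi A'$, because $\Pi A=0$. The estimate follows.
\end{proof}

Put $\mu=g^{L/10}$. We write $x\lesssim y$ if $x\le C^LN^Cy$, with $C$ independent of $g$. Note that $\cN\lesssim1$ and $\mathcal T\lesssim1$.

By Proposition \ref{p:eff}, the coefficients $c_j$ of the constraints are positive and comparable to $\mu^{10}$, in the sense of $\lesssim$. The coefficients $c_i$ of the $\mathsf h_i$ are positive and comparable to $\mu^{12}$. If the coupling of $\mathsf f_b$ is at least $g^{3/2}$, let $\lambda_b>0$ be its coefficient. Otherwise that coefficient is $\lesssim\mu^{15}$ in absolute value, and we put $\lambda_b=0$. One of the two couplings is at least $g^{1.3}/2\ge g^{3/2}$, so $\lambda_0+\lambda_1$ is comparable to $\mu^{13}$.

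We apply Lemma \ref{l:proj} three times. In each case $\|B\|/\Delta\lesssim\mu$, which the choice of $g$ and $L$ below makes small.

\paragraph{First reduction.} Take $A=\Hc+D$ and $B=R$ in \eqref{e:nf}. Then $\Delta=1/2$ and $\|B\|\lesssim\mu^{10}$. On the code space we obtain
\[
E_*-\sum_jc_j\bar O_j ,
\]
with an error $\lesssim\mu^{20}$.

\paragraph{Second reduction.} Take $A=\sum c_j(1-\bar O_j)$ and $E=E_*-\sum c_j\le E_*$, both sums running over the constraints. The kernel of $A$ is the range of $\iota$, whatever the values of the $c_j$, and $\Delta\gtrsim\mu^{10}$. The rest has norm $\lesssim\mu^{12}$. On $(\mathbb C^d)^{\otimes N}$ we obtain
\[
E+\frac Ma\Bigl(\sum_ic_i\mathsf h_i+\lambda_0\mathsf f_0+\lambda_1\mathsf f_1\Bigr),
\]
with an error $\lesssim\mu^{14}$.

\paragraph{Third reduction.} Take $A=(M/a)\sum_ic_i\mathsf h_i$. Its kernel is the range of $\mathcal H$, again whatever the values of the $c_i$, and $\Delta\gtrsim\mu^{12}$. The rest has norm $\lesssim\mu^{13}$. By \eqref{e:flag} we obtain
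\[
E+\lambda\bigl((1-\sigma)H_0'+\sigma H_1'\bigr),\qquad
\lambda=\frac{M(\lambda_0+\lambda_1)}{a\mathcal T},\qquad\sigma=\frac{\lambda_1}{\lambda_0+\lambda_1},
\]
with an error $\lesssim\mu^{14}$. Clearly $\sigma=s$ for $s\in\{0,1\}$.

\paragraph{Choice of the parameters.} Let $Y_1,Y_2,Y_3$ be the three rotations, and put $\cE=U^*Y_1Y_2\,\iota\,Y_3\mathcal H$. The following three quantities are $\lesssim\mu$:
\begin{itemize}
\item the final error divided by $\lambda$;
\item $\lambda$ divided by the height of the discarded spectrum above $E$;
\item $\|\cE-U^*\iota\mathcal H\|$.
\end{itemize}
Thus all small quantities are bounded by $(Cg^{1/10})^LN^C$, with a constant $C=C(r)$. Fix $g$ so that $Cg^{1/10}\le1/2$ and Propositions \ref{p:eff} and \ref{p:dec} hold. This fixes the threshold $\delta=g^{2\rho}$, which depends only on $r$.

Then let $L\ge5$ be the least power of $5$ with $2^{-L}N^C\le\epsilon/16$. The uses of Lemma \ref{l:proj} are justified, and (R1) and (R2) follow. Since $L=O(\log(N/\epsilon))$, the number of spins, the decoding time and $1/\lambda$ are polynomial.

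\subsection{Sampling and adiabatic evolution}

\paragraph{Proof of (R3).} The decoder applies Proposition \ref{p:dec} to the $\nu$ patches holding the copies of each system bit. Let $\Psi$ be the normalized part of $\iota\mathcal H\psi$ that belongs to the rounds after $k_*$. Then $\|\cE\psi-U^*\Psi\|\le\epsilon/2$. The vector $\Psi$ lies in the subspace $\mathcal C$ spanned by the $\ket\gamma$ in which all copies of each bit agree. In $\Psi$, these common values have the law $|\psi(x)|^2$.

For the $l$th bit, let $\Pi_b^l$ project onto the configurations decoded to $b$. Let $\bar\Pi_b^l$ project onto the vectors of $\mathcal C$ whose copies of that bit equal $b$. Proposition \ref{p:dec} gives
\[
\bigl\|(\Pi_b^lU^*-U^*\bar\Pi_b^l)\big|_{\mathcal C}\bigr\|\le2\cdot2^{-\nu}.
\]
So $U^*$ intertwines the measurement isometries $\sum_b\bar\Pi_b^l\otimes\ket b$ and $\sum_b\Pi_b^l\otimes\ket b$, up to an error $4\cdot2^{-\nu}$. Composing them over $l=1,\dots,n$ gives an error at most $4n2^{-\nu}\le\epsilon/4$. The total variation distance of outcomes is at most the distance of the vectors. This proves (R3), and with it the theorem. \qed

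\paragraph{Proof of the corollary.} For each $s$, (R1) and (R2) give a unique ground state and a gap at least $\lambda(\Delta-2\epsilon)\ge\lambda\Delta/2\ge1/\poly$. No regularity of $\lambda$ or $\sigma$ as functions of $s$ is needed.

We use the adiabatic theorem of \cite{JRS}. For a $C^2$ path with a unique ground state and gap at least $\Delta'$, traversed in time $\tau$, it bounds the distance of the evolved state from the final ground state, up to a phase, by
\[
\frac C\tau\,\max_s\Bigl(\frac{\|\dot\bH\|+\|\ddot\bH\|}{\Delta'^2}+\frac{\|\dot\bH\|^2}{\Delta'^3}\Bigr).
\]
This is at most $\epsilon$ for a polynomial $\tau$. The final ground state is $\cE\psi$, where $\psi$ is the ground state of an operator within $\epsilon$ of $H_1$. Hence $\psi$ is within $O(\epsilon/\Delta)$ of the ground state of $H_1$, and (R3) concludes the proof. \qed

\end{document}
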